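# Blocks of graded Lie algebras with integral and modular coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig and Yun decomposed the equivariant derived category of the nilpotent cone of a $\mathbb Z/m$-graded Lie algebra, with coefficients of characteristic zero. We determine the blocks of this category with $\ell$-adic integral and mod $\ell$ coefficients, for every prime $\ell$, bad primes included. Along the way we prove Mautner's cleanness conjecture.

## 1. Introduction

### 1.1. Setting

All varieties are over $\mathbb C$. Let $G$ be a connected reductive group and let $m\ge0$. A grading $\mathfrak g=\bigoplus_{j\in\mathbb Z/m}\mathfrak g_j$ means:

- for $m>0$, the decomposition into the $e^{2\pi ij/m}$-eigenspaces of an automorphism $\theta$ of $G$ with $\theta^m=1$;
- for $m=0$, the weight decomposition of a rational cocharacter $\lambda$ of $G$ with integral weights on $\mathfrak g$.

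The connected subgroup $G_0$ with Lie algebra $\mathfrak g_0$ has finitely many orbits on the set $\mathcal N$ of nilpotent elements of $\mathfrak g_1$. Write $G_0(x)$ for the stabilizer of $x$, and put
$$A_x=\pi_0(G_0(x)),\qquad D(G,\Lambda)=D^b_{G_0}(\mathcal N,\Lambda).$$
For a finitely generated $\Lambda A_x$-module $V$, let $\Delta(x,V)$ be the extension by zero of the corresponding local system on $G_0x$. A *block* of $D(G,\Lambda)$ is a nonzero direct summand that is not a direct sum of two nonzero triangulated subcategories.

Fix a prime $\ell$ and a finite extension $\mathbb K$ of $\mathbb Q_\ell$, with ring of integers $\mathbb O$ and residue field $k$. We assume that $\mathbb K$ and $k$ split the finitely many finite groups occurring below. For $\mathbb F\in\{\mathbb K,k\}$, let $\mathcal I_{\mathbb F}(G)$ be the set of $G_0$-classes of pairs $(x,\rho)$, where $x\in\mathcal N$ and $\rho$ is a simple $\mathbb FA_x$-module.

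Let $\mu$ be a rational cocharacter of $G_0$ and let $N\in\mathbb Z$. Denote by $\mathfrak l^\mu_N$, $\mathfrak u^\mu_N$, $\mathfrak p^\mu_N$ the sums of the $\mu$-weight spaces in $\mathfrak g_{N\bmod m}$ of weight $=N$, $>N$, $\ge N$ respectively. The family $\mathfrak p^\mu_*$ is a *spiral* [LY].

The sum $\bigoplus_N\mathfrak l^\mu_N$ is the Lie algebra of a connected reductive $\mathbb Z$-graded subgroup $L^\mu$. For $m>0$ this is the connected fixed group of $\theta\circ\operatorname{Ad}\exp(-2\pi i\mu/m)$. For $m=0$ it is the Levi subgroup $Z_G(\mu-\lambda)$.

Call a $\mathbb Z$-graded group $M$ *distinguished* if it is graded by $h/2$, where $(y,h,f)$ is an $\mathfrak{sl}_2$-triple with $y$ distinguished in $\mathfrak m$. Then $M_0y$ is open in $\mathfrak m_1$, $M_0(y)^\circ=Z(M)^\circ$, and $\pi_0M_0(y)=\pi_0Z_M(y)$.

A *cuspidal datum* for $G$ is a pair $(M,C)$. Here $M=L^\mu$, taken with its grading, is distinguished, and $C=\Delta(y,\rho)\in D(M,\mathbb K)$, where $y$ is as above and $(y,\rho)$ is a cuspidal pair of $M$ in the sense of [L1]. Let $\mathfrak T(G)$ be the set of $G_0$-classes of cuspidal data. By [LY, 1.2, 3.1(d)], these are the admissible systems of Lusztig and Yun.

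### 1.2. Known results

The main theorem of [LY], stated there for simply connected $G$, is a decomposition
$$D(G,\mathbb K)=\bigoplus_{\xi\in\mathfrak T(G)}D(G,\mathbb K)_\xi. \tag{1.1}$$
It generalizes results of [L1], [L2] and [RR]. Write $\Psi:\mathcal I_{\mathbb K}(G)\to\mathfrak T(G)$ for the resulting map. Lusztig–Yun [LY2, LY3] and Liu [Li] went on to describe the simple objects of each summand, in terms of degenerate double affine Hecke algebras. All of this uses coefficients of characteristic zero.

For modular coefficients, recall that a good prime $\ell$ is *rather good* for $G$ if $\ell\nmid|\pi_0Z(G)|$. It is *very good* if $\ell\nmid n$ for every factor of type $A_{n-1}$. The best results I know are the following.

- For $m=1$ and $\ell$ rather good, Achar, Henderson, Juteau and Riche [AHJR, Theorem 1.6] proved the mod $\ell$ analogue of (1.1), assuming Mautner's cleanness conjecture. They proved that conjecture when $\ell\nmid|W|$, and in types $A$, $B_4$, $C_3$, $D_5$ and the exceptional types. Achar and Chatterjee [AC] began a program for the remaining classical groups.
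- For $m=0$, Chatterjee [C1, C2] developed a theory of parity sheaves, assuming restrictions on $\ell$ and conjectures that include Mautner's. A modular block decomposition is stated as a long-term goal in [C2].

I know of no previous determination of the modular blocks for general $m$, or at bad primes.

### 1.3. New results

Let $\mathfrak T^\ell(G)\subset\mathfrak T(G)$ consist of the classes $(M,C)$ such that $\ell$ is very good for $M$. A cuspidal datum for $L^\mu$ is also one for $G$; write $\eta\mapsto[\eta]$ for the resulting map $\mathfrak T(L^\mu)\to\mathfrak T(G)$.

**Theorem A.** *Let $G$ be any connected reductive group with a $\mathbb Z/m$-grading, $m\ge0$. Let $\ell$ be any prime and $\Lambda\in\{\mathbb O,k\}$. There are a canonical retraction $r:\mathfrak T(G)\to\mathfrak T^\ell(G)$ and a decomposition*
$$D(G,\Lambda)=\bigoplus_{\xi\in\mathfrak T^\ell(G)}D(G,\Lambda)_\xi$$
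*with the following properties.*

1. *Every summand is a block.*
2. *If $(x,\rho)\in\mathcal I_{\mathbb K}(G)$ and $V$ is an $\mathbb OA_x$-lattice in $\rho$, then $\Delta(x,\Lambda\otimes V)$ lies in the block $r\Psi(x,\rho)$.*
3. *Spiral induction maps $D(L^\mu,\Lambda)_\eta$ into $D(G,\Lambda)_{[\eta]}$.*

In particular, (1.1) is defined over $\mathbb O$ exactly when $\mathfrak T^\ell(G)=\mathfrak T(G)$. In general, the fibres of $r$ say which summands merge.

The map $r$ replaces the central character of $(M,C)$ by its prime-to-$\ell$ part. It keeps each simple factor of $M$ for which $\ell$ is very good, and replaces each other factor by a Levi subgroup:

| Factor and prime | Replacement |
|---|---|
| $A_{n-1}$, with $n=\ell^ad$ and $\ell\nmid d$ | $(A_{d-1})^{\ell^a}$ |
| $E_6$, $\ell=2$ | $2A_2$ |
| $E_7$, $\ell=3$ | $(3A_1)''$ |
| all other cases | a maximal torus |

**Theorem B** (Mautner's conjecture [AHJR, Conjecture 1.2]). *Let $\ell$ be rather good for $G$. Let $\mathcal E$ be the reduction mod $\ell$ of a characteristic-zero cuspidal local system on a nilpotent orbit, and let $j$ be the inclusion of that orbit into the nilpotent cone. Then $j_!\mathcal E\cong j_*\mathcal E$.*

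**Example.** For the cyclic quiver, $\mathfrak T(G)$ is the set of classes of triples $(d,f,\chi)$ of [LY, 0.7]. The blocks mod $\ell$ are indexed by the classes with $\ell\nmid d$.

Lusztig and Yun allow any degree $\mathfrak g_e$ in place of $\mathfrak g_1$. That case reduces to ours by passing to the reductive subalgebra $\bigoplus_j\mathfrak g_{je}$, which leaves the category unchanged.

**Method and credit.** Sections 2 and 3 adapt the geometry of [L2] and [LY]. The main new step is Theorem 4.3. It replaces the decomposition theorem by an algebraic correspondence that splits a restriction map for a Steinberg variety. Splitting by closures of graphs is familiar from motives of cellular spaces [Ka], and characteristic-zero splittings for Steinberg varieties go back to [KL]. The shape of Theorem A was suggested by Enguehard's classification of unipotent blocks at bad primes [En].

## 2. Spirals with arbitrary coefficients

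Sheaf functors are derived, $\mathbb D$ is Verdier duality, and $\operatorname{Hom}^\bullet=\bigoplus_i\operatorname{Hom}(-,-[i])$.

### 2.1. Labels

A simple module *occurs* in a stalk $K_x$ if it is a composition factor of $H^\bullet(K_x)$. Every $K\in D(G,\mathbb F)$ is an iterated extension of shifts of objects $\Delta(x,\rho)$ with $\rho$ occurring in $K_x$.

Given a labelling of $\mathcal I_{\mathbb F}(G)$, let $D(G,\mathbb F)_b$ consist of the objects in whose stalks only pairs of label $b$ occur. If $\operatorname{Hom}^\bullet$ vanishes between objects $\Delta(x,\rho)$ with different labels, then $D(G,\mathbb F)$ is the direct sum of these subcategories. Every direct sum decomposition arises in this way, because the $\Delta(x,\rho)$ are indecomposable and generate.

For $\Lambda\in\{\mathbb K,\mathbb O,k\}$ we have:

**(2.1)** $\operatorname{Hom}^\bullet(K,K')$ vanishes if and only if it vanishes after forgetting equivariance.

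Indeed, there is a spectral sequence $H^p(BG_0,\operatorname{Hom}^q_{\mathcal N}(K,K'))\Rightarrow\operatorname{Hom}^{p+q}(K,K')$. Since $G_0$ is connected, the term with $p=0$ and $q$ minimal is nonzero and survives.

### 2.2. Induction and restriction

Fix $\mu$ and drop it from superscripts. Let $P_0=L_0U_0$ be the parabolic subgroup of $G_0$ with Lie algebra $\mathfrak p_0$. Consider the projection $\pi:\mathfrak p_1\to\mathfrak l_1$ and the proper map $c:G_0\times^{P_0}\mathfrak p_1\to\mathcal N$. Put
$$\operatorname{Ind}_\mu K=c_!\widetilde K,\qquad \operatorname{Res}_\mu K'=\pi_!(K'|_{\mathfrak p_1}),$$
where $\widetilde K$ is the $G_0$-equivariant complex corresponding to $\pi^*K$. We use three standard properties.

**(F1)** Up to an even shift, $\operatorname{Res}_\mu$ is left adjoint to $\operatorname{Ind}_\mu$. Induction commutes with extension of scalars, and with $\mathbb D$ up to shift. This holds because $c$ is proper and $\pi$ is a vector bundle.

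**(F2)** Both functors are transitive. Let $\nu$ be a rational cocharacter of $L_0^\mu$, and put $\mu'=\mu+\epsilon(\nu-\mu)$ for small rational $\epsilon>0$. Then $L^{\mu'}=(L^\mu)^\nu$ and $\mathfrak p_N^{\mu'}=\mathfrak u^\mu_N\oplus(\mathfrak l^\mu_N\cap\mathfrak p_N^\nu)$. Base change gives
$$\operatorname{Ind}_{\mu'}=\operatorname{Ind}_\mu\operatorname{Ind}^{L^\mu}_\nu,\qquad \operatorname{Res}_{\mu'}=\operatorname{Res}^{L^\mu}_\nu\operatorname{Res}_\mu.$$

**(F3)** Let $m=0$ and $\bar\mu=2\lambda-\mu$. Braden's theorem [Br], applied to a positive multiple of $\mu-\lambda$, gives $\mathbb D\operatorname{Res}_\mu\cong\operatorname{Res}_{\bar\mu}\mathbb D$. Hence $\operatorname{Res}_{\bar\mu}$ is right adjoint to $\operatorname{Ind}_\mu$ up to shift.

**Lemma 2.1** (Mackey filtration). *The object $\operatorname{Res}_\mu\operatorname{Ind}_\nu K$ is an iterated extension of even shifts of objects*
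$$\operatorname{Ind}^{L^\mu}_{g\nu}\operatorname{Res}^{L^{g\nu}}_\mu(gK),$$
*where $g\in G_0$ and the conjugate $g\nu$ commutes with $\mu$.*

*Proof.* Stratify $G_0/P_0^\nu$ by $P_0^\mu$-orbits. By the Bruhat decomposition, each orbit contains a point $gP_0^\nu$ with $g\nu$ commuting with $\mu$. Use unprimed letters for $\mu$ and primed letters for $g\nu$. Put
$$V=\mathfrak p_1\cap\mathfrak p_1',\qquad Q=L_0\cap P_0',\qquad \mathfrak q=\mathfrak l_1\cap\mathfrak p_1'.$$
Pulling $gK$ back along $V\to\mathfrak l'_1$ defines compatible complexes on
$$P_0\times^{P_0\cap P_0'}V\longleftarrow P_0\times^QV\longrightarrow L_0\times^QV.$$
The orbit contributes the $!$-pushforward from the left space to $\mathfrak l_1$. Both arrows are affine space bundles and commute with the maps to $\mathfrak l_1$. Up to an even shift, we may therefore push forward from the right space, and we do so through $L_0\times^Q\mathfrak q$.

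The joint weight decomposition shows that the $Q$-equivariant linear map
$$V\to\mathfrak q\times_{\mathfrak l_1\cap\mathfrak l_1'}(\mathfrak l_1'\cap\mathfrak p_1)$$
is surjective. By base change, the pushforward from $V$ to $\mathfrak q$ is an even shift of the pullback of $\operatorname{Res}^{L'}_\mu(gK)$. The remaining pushforward is $\operatorname{Ind}^L_{g\nu}$. ∎

### 2.3. Stalks

For $x\in\mathcal N$, choose an $\mathfrak{sl}_2$-triple $(x,h,f)$ with $h\in\mathfrak g_0$ and $f\in\mathfrak g_{-1}$, and regard $h$ as a cocharacter. Let $R_x$ be the centralizer of the triple in $G_0$. It is a Levi factor of $G_0(x)$, and $G_0(x)\subset P_0^{h/2}$ (see [LY, 2.3, 2.9]).

Choose a maximal torus $S$ of $R_x$ and set
$$L_x=L^{h/2},\qquad M_x=Z_{L_x}(S),\qquad B_x=Z_{R_x}(S)/S\subset A_x.$$
Then $M_x=L^{h/2+z}$ for a small generic rational cocharacter $z$ of $S$.

**Lemma 2.2.**

(a) *For both $L_x$ and $M_x$, the element $x$ lies in the open orbit. The component groups are $A_x$ and $B_x$ respectively, and $M_x$ is distinguished.*

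(b) *Let $\mu=h/2$, respectively $\mu=h/2+z$. Then $x+\mathfrak u_1^\mu\subset G_0x$. Up to an even shift, $H^\bullet(\operatorname{Res}_\mu K)_x\cong H^\bullet(K_x)$ as modules over $A_x$, respectively $B_x$.*

(c) *$\Delta_G(x,V)\cong\operatorname{Ind}_{h/2}\Delta_{L_x}(x,V)$.*

*Proof.* The map $\operatorname{ad}x$ sends the $h$-weight space of weight $n\ge0$ onto that of weight $n+2$. It commutes with $z$ and raises the grading by one. Since $z$ is small, $[\mathfrak l_0,x]=\mathfrak l_1$ and $[\mathfrak u_0,x]=\mathfrak u_1$ for both choices of $\mu$.

The first equality gives openness. The stabilizers are $R_x$ and $Z_{R_x}(S)$. The latter has identity component $S$, which is central in $M_x$. This proves (a).

Orbits of unipotent groups on affine varieties are closed, so the second equality gives $U_0x=x+\mathfrak u_1$. The cohomology sheaves of $K$ are constant on this affine space, which proves (b).

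For $\mu=h/2$ we get $\pi^{-1}(L_0x)=P_0x$. Since $G_0(x)\subset P_0$, the map $G_0\times^{P_0}P_0x\to G_0x$ is an isomorphism. This proves (c). ∎

**Lemma 2.3.** *Suppose $|A_x|$ is invertible in $\mathbb F$. Let $j$ be the inclusion of $G_0x$, and let $K,K'\in D(G,\mathbb F)$.*

(a) *If no simple $B_x$-module occurs in both $K_x$ and $K'_x$, then $\operatorname{Hom}^\bullet(j^*K,j^*K')=0$.*

(b) *If $G$ is distinguished and $G_0x$ is open, then $B_x=A_x$ and the converse of (a) holds. Moreover, $\operatorname{Hom}^\bullet(\Delta(x,\rho),\Delta(x,\rho'))$ is concentrated in even degrees.*

*Proof.* Use the spectral sequence
$$\big(H^p(BR_x^\circ,\mathbb F)\otimes\operatorname{Hom}^q(K_x,K'_x)\big)^{A_x}\Rightarrow\operatorname{Hom}^{p+q}(j^*K,j^*K').$$
An automorphism of $R_x^\circ$ fixing $S$ pointwise is inner. So $B_x$ acts trivially on $H^\bullet(BR^\circ_x,\mathbb F)$, which gives (a). In (b), $R_x^\circ$ is a central torus. Only even $p$ contribute, and the term with $p=0$ in the lowest nonzero row survives. ∎

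For $m=0$, call $K\in D(G,\mathbb F)$ *cuspidal* if $\operatorname{Res}_\mu K=0$ whenever $L^\mu\ne G$. Lemmas 2.2 and 2.1 give, respectively:

**(2.2)** If $K\neq0$ is cuspidal, then $G$ is distinguished and $K$ has zero stalks off the open orbit.

**(2.3)** For any $m$, if $C=\Delta(y,\rho)\in D(L^\mu,\mathbb F)$ is cuspidal, then $\operatorname{Res}_\mu\operatorname{Ind}_\mu C$ is an iterated extension of even shifts of objects $\Delta(y,\rho')$.

For (2.3), a nonzero Mackey term requires a graded inclusion $L^{g\mu}\subset L^\mu$. By dimension this is an equality, and the term is $gC$.

## 3. Characteristic zero

An extension by zero $j_!\mathcal E$ is *clean* if $j_!\mathcal E\cong j_*\mathcal E$. We use the following results of Lusztig for $m=0$ and coefficients $\mathbb K$ ([L2, 4.4, 7.5, 11.2]; see also [LY, 1.2, 1.5, 3.8]).

**(L1)** For a cuspidal datum $(M,C)$, the object $C$ is cuspidal and clean.

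**(L2)** Every simple equivariant perverse sheaf is, up to shift, a summand of $\operatorname{Ind}_\mu C$ for some cuspidal datum $(L^\mu,C)$.

**(L3)** For a cuspidal datum $(M,\Delta(y,\rho))$, the map $\pi_0M_0(y)\to\pi_0G_0(y)$ is an isomorphism.

We recall how (1.1) follows for any reductive $G$ and any $m$. Let $D(G,\mathbb K)_\xi$ be the thick subcategory generated by the $\operatorname{Ind}_\mu C$ with $(L^\mu,C)\in\xi$. These subcategories are mutually orthogonal by (F1), (F3), (L1) and Lemmas 2.1 and 2.3. They generate by Lemma 2.2(c), (L2) and (F2). Consequently:

**(3.1)** $\Psi(x,\rho)=\xi$ if and only if $\rho$ occurs in $(\operatorname{Ind}_\mu C)_x$ for some $(L^\mu,C)\in\xi$.

Induction maps the summand $\eta$ into the summand $[\eta]$. By adjunction, restriction maps the summand $\xi$ into the sum of the summands $\eta$ with $[\eta]=\xi$. Lemma 2.2(b) now gives, for any constituent $\sigma$ of $\rho|_{B_x}$,
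$$\Psi_G(x,\rho)=[\Psi_{L_x}(x,\rho)]=[\Psi_{M_x}(x,\sigma)]. \tag{3.2}$$

Let $(M,\Delta(y,\rho))$ be a cuspidal datum with $M=L^\mu$. Take the triple of $y$ inside $\mathfrak m$ and put $S=Z(M)^\circ$. Then $\mu-h/2$ is a rational cocharacter of $S$, so $\mu$ and $h/2$ act in the same way on $\mathfrak g^S$. Hence $M=Z_{L_y}(S)$, and $S$ is a maximal torus of $R_y$. Applying (L3) to $L_y$, we obtain
$$M=M_y,\qquad B_y=A_y. \tag{3.3}$$
Thus $(y,\rho)$ may be viewed in $\mathcal I_{\mathbb K}(G)$, and $\Psi(y,\rho)$ is the class of the datum. In particular $\Psi$ is surjective.

**Proposition 3.1.** *Each $D(G,\mathbb K)_\xi$ is a block.*

*Proof.* Keep the notation above and put $C=\Delta_M(y,\rho)$. We claim that $\rho$ occurs in $K_y$ for every nonzero summand $K$ of $\operatorname{Ind}_\mu C$. This suffices: in any decomposition of $D(G,\mathbb K)_\xi$, all generators must then lie in the summand containing $\Delta_G(y,\rho)$.

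By adjunction, $\operatorname{Hom}^\bullet(\operatorname{Res}_\mu K,C)\ne0$. Since $C$ is clean, Lemma 2.3 shows that $\rho$ occurs in
$$H^\bullet(\operatorname{Res}_\mu K)_y=H_c^\bullet(y+\mathfrak u^\mu_1,K).$$
By (2.3) this space lies in even degrees. So $\rho$ has positive multiplicity in its $A_y$-equivariant Euler characteristic.

Let $\Omega$ be the complement of the $S$-fixed locus in $y+\mathfrak u_1^\mu$. Choose $\mathbb G_m\to S$ acting without fixed points on $\Omega$. Then $H^\bullet_{\mathbb G_m}(\Omega,\mathbb D(K|_\Omega))$ is finite-dimensional. The Gysin sequence is equivariant for $M_0(y)$, since $S$ is central in that group. Therefore $\Omega$ contributes zero to the equivariant Euler characteristic.

The fixed locus is an affine subspace of $y+\mathfrak u_1^{h/2}\subset G_0y$. It contributes the Euler characteristic of $K_y$, and the claim follows. ∎

## 4. Cuspidal sheaves modulo a rather good prime

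### 4.1. Extending homology classes

Write $\omega$ for the dualizing complex.

**Lemma 4.1.** *Let a connected algebraic group $H$ act on a variety $Z$, and let $\mathcal F$ be an equivariant $k$-local system on $Z$. Let $Y\subset Z$ be an invariant open subset of the form $H\times^AX$. Assume that:*

- *$A\subset H$ is finite of order prime to $\ell$;*
- *$X$ is smooth and equidimensional;*
- *$H^\bullet_c(X,\mathcal F|_X)\to H^\bullet(X,\mathcal F|_X)$ is surjective.*

*Then the restriction map $H^\bullet_H(Z,\mathcal F\otimes\omega_Z)\to H^\bullet_H(Y,\mathcal F\otimes\omega_Y)$ is surjective.*

*Proof.* Put $Y'=H\times X$, $d=\dim Y'$ and $\mathcal F_X=\mathcal F|_X$. Let $q:Y'\to Y$ be the finite étale quotient map and $p:Y'\to X$ the projection. The map $(q,p):Y'\to Y\times X$ is finite.

Let $(a,b):W\to Z\times X$ be the normalization of $Z\times X$ in $Y'$. This morphism is finite and $W$ is normal. The preimage of $Y\times X$ is $Y'$, which is dense and open in $W$. The group $H$ acts on $W$, with $a$ equivariant and $b$ invariant.

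Equivariance gives an isomorphism $p^*\mathcal F_X\cong q^*\mathcal F$. Restriction of local systems from a normal variety to a dense open subset is fully faithful. So this isomorphism extends to an equivariant isomorphism $b^*\mathcal F_X\cong a^*\mathcal F$.

The fundamental class of $W$ now gives a morphism
$$b^*\mathcal F_X\to a^*\mathcal F\otimes\omega_W[-2d]=a^!(\mathcal F\otimes\omega_Z)[-2d].$$
By adjunction we obtain the second arrow below, in $D^b_H(Z,k)$:
$$R\Gamma_c(X,\mathcal F_X)\otimes k_Z=\mathrm{pr}_{Z!}\,\mathrm{pr}_X^*\mathcal F_X\longrightarrow a_!b^*\mathcal F_X\longrightarrow\mathcal F\otimes\omega_Z[-2d].$$
The first arrow is the adjunction unit for the finite map $(a,b)$. Thus each $u\in H_c^\bullet(X,\mathcal F_X)$ defines a class in $H^\bullet_H(Z,\mathcal F\otimes\omega_Z)$.

Over $Y$ we have $a=q$ and $\omega_Y[-2d]=k_Y$, and the second arrow is the trace. The class therefore restricts to $\operatorname{tr}_q(p^*\bar u)$, where $\bar u$ is the image of $u$ in $H^\bullet(X,\mathcal F_X)$.

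The map $u\mapsto\bar u$ is onto by assumption. The map $p^*:H^\bullet(X,\mathcal F_X)\to H_H^\bullet(Y',q^*\mathcal F)$ is an isomorphism. Finally, $\operatorname{tr}_q$ is onto because $\operatorname{tr}_q q^*=|A|$. ∎

### 4.2. Cleanness

In this subsection $m=0$ and $\ell$ is rather good for $G$. By [AHJR, Lemmas 2.1, 2.2], this condition passes to Levi subgroups, and it is equivalent to $\ell\nmid|\pi_0Z_G(x)|$ for all nilpotent $x$.

The group $R_x$ is the centralizer in $Z_G(x,h,f)$ of its rational cocharacter $\lambda-h/2$. Centralizers of tori in connected groups are connected, so $A_x$ embeds in $\pi_0Z_G(x)$. Hence $\ell\nmid|A_x|$, and reduction identifies $\mathcal I_{\mathbb K}(G)$ with $\mathcal I_k(G)$. For a cuspidal datum with $C=\Delta(y,\rho)$, put $C_\Lambda=\Delta(y,\Lambda\otimes V)$, where $V$ is a lattice in $\rho$.

**Lemma 4.2.** *For $0\ne K\in D(G,k)$, there is a cuspidal datum $(L^\mu,C)$ with $\operatorname{Hom}^\bullet(K,\operatorname{Ind}_\mu C_k)\neq0$.*

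*Proof.* Choose $L^\nu$ of minimal dimension with $\operatorname{Res}_\nu K\ne0$. By (F1) and (F2) we may replace $K$ by this restriction, which is cuspidal. Then (2.2) applies.

Let $x$ lie in the open orbit and let $\sigma$ occur in $K_x$. By (3.1), the lift of $\sigma$ occurs in some $(\operatorname{Ind}_\mu C)_x$. By universal coefficients, $\sigma$ occurs in $(\operatorname{Ind}_\mu C_k)_x$. Now apply Lemma 2.3(b). ∎

**Theorem 4.3.** *Suppose $G$ is distinguished, and let $x$ lie in the open orbit.*

(a) *For every cuspidal datum $(L^\mu,C)$, the $\mathbb O$-module $H^\bullet(\operatorname{Ind}_\mu C_{\mathbb O})_x$ is torsion-free.*

(b) *For every cuspidal datum of the form $(G,C)$, the object $C_k$ is cuspidal and clean.*

*Proof.* We use induction on $\dim G$. Passing to $G/Z(G)^\circ$ changes neither the hypotheses nor the conclusions. So assume $G$ is semisimple. Then $A=G_0(x)$ is finite of order prime to $\ell$. Let $j$ be the inclusion of the open orbit.

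(a) We may assume $L=L^\mu\ne G$. Let $C^\vee$ be defined by the dual local system, which is again cuspidal. By induction, $C_k$ and $C_k^\vee$ are cuspidal and clean. Put
$$I=\operatorname{Ind}_\mu C_k,\qquad I^\vee=\operatorname{Ind}_\mu C_k^\vee.$$
By cleanness and (F1), $\mathbb DI^\vee$ is a shift of $I$.

*Step 1: $\operatorname{Hom}^\bullet(I,I)$ lies in even degrees.* This follows from (F1), (2.3) and Lemma 2.3(b) for $L$.

*Step 2: the restriction map*
$$\operatorname{Hom}^\bullet(I,I)\to\operatorname{Hom}^\bullet(j^*I,j^*I)=\operatorname{End}_A(H^\bullet I_x) \tag{4.1}$$
*is surjective.*

Let $E=G_0\times^{P_0}\mathfrak p_1$. Let $E^\circ=G_0\times^{P_0}\pi^{-1}(L_0y)$, where $L_0y\subset\mathfrak l_1$ is the open orbit. The complex $\widetilde{C_k}$ is the extension by zero of a local system $\mathcal L$ on $E^\circ$. It is clean by smooth base change.

Let $Z=E^\circ\times_{\mathfrak g_1}E^\circ$, with its map $s:Z\to\mathfrak g_1$ and the local system $\mathcal F=\mathcal L^\vee\boxtimes\mathcal L$. The Künneth formula gives $I\otimes I^\vee=s_!\mathcal F^\vee$. Hence
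$$R\mathcal Hom(I,\mathbb DI^\vee)=\mathbb D(I\otimes I^\vee)=s_*(\mathcal F\otimes\omega_Z).$$
Up to shift, (4.1) is therefore the restriction map of Lemma 4.1 for $H=G_0$ and
$$Y=s^{-1}(G_0x)=G_0\times^A(X_1\times X_1),$$
where $X_1$ is the fibre of $E^\circ$ over $x$.

It remains to check the hypotheses of that lemma. The fibre $\overline X_1$ of $E$ over $x$ is projective. The action map $G_0\times\overline X_1\to E$ is étale, because $G_0\to\mathfrak g_1$, $g\mapsto gx$, is étale. So $\overline X_1$ is smooth and equidimensional, and $\mathcal L$ extends cleanly from $X_1$ to $\overline X_1$. It follows that
$$H_c^\bullet(X_1,\mathcal L)\xrightarrow{\ \sim\ }H^\bullet(X_1,\mathcal L).$$
The same holds for $\mathcal L^\vee$, and by Künneth for $\mathcal F$ on $X_1\times X_1$. This proves Step 2.

*Step 3.* By Steps 1 and 2, $H^\bullet I_x$ has no nonzero $A$-endomorphism of odd degree. So each isotypic component of $H^\bullet I_x$ lies in degrees of a single parity.

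Since $\ell\nmid|A|$, the universal coefficient sequence decomposes into isotypic components. Torsion in a component of $H^\bullet(\operatorname{Ind}_\mu C_{\mathbb O})_x$ would contribute to two consecutive degrees of the corresponding component of $H^\bullet I_x$. This proves (a).

(b) Write $C=\Delta(x,\rho)$. Suppose $\operatorname{Res}_\nu C_k\ne0$ with $L^\nu\neq G$. Apply Lemma 4.2 to $L^\nu$ and use (F1) and (F2). We obtain a cuspidal datum $(L^\mu,C')$ with $L^\mu\ne G$ and
$$\operatorname{Hom}^\bullet(C_k,\operatorname{Ind}_\mu C'_k)\ne0.$$
By Lemma 2.3, the reduction of $\rho$ occurs in $(\operatorname{Ind}_\mu C_k')_x$. By (a), $\rho$ occurs in $(\operatorname{Ind}_\mu C')_x$. Lemma 2.3 then gives $\operatorname{Hom}^\bullet(C,\operatorname{Ind}_\mu C')\ne0$, contradicting (L1).

Thus $C_k$ is cuspidal, and so is $C_k^\vee$. By (F3), $\mathbb DC_k^\vee$ is cuspidal. By (2.2), it has zero stalks off the open orbit. It is a shift of $j_*j^*C_k$, so $C_k$ is clean. ∎

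### 4.3. Proof of Theorem B

Take $m=1$, and let $(y,\rho)$ be the cuspidal pair. The element $y$ is distinguished [L1, 2.8], hence even. So $L_y=G$, graded by $h/2$, and $(y,\rho)$ defines a cuspidal datum $(L_y,C)$.

Lemma 2.2(c) gives $j_!\mathcal E=\operatorname{Ind}_{h/2}C_k$ and $j_!\mathcal E^\vee=\operatorname{Ind}_{h/2}C_k^\vee$. By Theorem 4.3(b) and (F1), $\mathbb D(j_!\mathcal E^\vee)$ is a shift of $j_!\mathcal E$. It is also a shift of $j_*\mathcal E$. Hence $j_*\mathcal E$ has zero stalks off the orbit. ∎

## 5. The retraction $r$

From now on $\ell$ is arbitrary. For a character $\chi$ of finite order, let $\chi'$ be its prime-to-$\ell$ part; it is a power of $\chi$. Call two irreducible $\mathbb K$-representations of a finite group *adjacent* if their reductions have a common composition factor. Adjacency generates the partition into Brauer blocks.

### 5.1. Simple factors

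Let $m=0$. Let $\prod_iG_i$ be the simply connected cover of the derived group, with each $G_i$ quasi-simple. Let $F$ be the preimage of $Z(G)^\circ$ in this product.

Orbits in $\mathfrak g_1$ are products of orbits, and $A_x$ is the quotient of $\prod_iA_{x_i}$ by the image of $F$. Cuspidal pairs are likewise determined factor by factor [L1, 10.1]. This gives inclusions
$$\mathcal I_{\mathbb F}(G)\subset\prod_i\mathcal I_{\mathbb F}(G_i),\qquad\mathfrak T(G)\subset\prod_i\mathfrak T(G_i). \tag{5.1}$$
In each case the image consists of the tuples whose central character is trivial on $F$. On underlying complexes, induction commutes with external products. By (3.1), $\Psi$ is computed factor by factor and preserves central characters.

We use the following part of Lusztig's classification [L1, §§10–15], for $H$ quasi-simple and simply connected. For component groups and centralizers see also [Ca, §13.1].

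- If $H=SL_n$, each central character, of order $d$ say, belongs to exactly one $H$-class of cuspidal pairs of Levi subgroups. The Levi has type $(A_{d-1})^{n/d}$ and the orbit is regular.
- In types $B,C,D$, the centre and all component groups of nilpotent centralizers are $2$-groups.
- In exceptional types, the proper Levi subgroups with cuspidal pairs are the maximal tori, $2A_2\subset E_6$, and $(3A_1)''\subset E_7$. The last two have one cuspidal pair for each nontrivial character of $Z(H)$, supported on the regular orbit.
- For $H=G_2,F_4,E_6,E_7,E_8$, the cuspidal pairs of $H$ have $A_y\cong Z(H)\times\mathfrak S_t$, with $t=3,4,2,3,5$ respectively. They are given by $\chi\otimes\mathrm{sgn}$ with $\chi$ faithful.

Suppose a reductive group $M$ has a cuspidal pair. Its central character factors through $\pi_0Z(M)$ and is faithful on the centre of each factor $SL_n$ of the simply connected cover. Conversely, the centre of that cover surjects onto $\pi_0Z(M)$. Hence:

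**(5.2)** If $M$ has a cuspidal pair, then $\ell$ is very good for $M$ if and only if it is rather good for $M$.

In particular, $\mathfrak T^\ell(G)=\mathfrak T(G)$ when $m=0$ and $\ell$ is rather good for $G$.

**Lemma 5.1.** *Let $(y,\rho)$ be a cuspidal pair of $M$ with central character $\chi$. If $\ell$ is not very good for $M$, then $\rho$ is adjacent to a noncuspidal representation $\sigma$ with central character $\chi'$.*

*Proof.* First let $M$ be quasi-simple and simply connected. In type $A$, take $\sigma=\chi'$, which is not faithful. In types $B,C,D$ we have $\ell=2$, and we take $\sigma$ trivial.

In exceptional types, suppose $\ell\le t$. The projective cover of $\mathrm{sgn}$ mod $\ell$ has dimension divisible by $\ell$, and its character contains $\mathrm{sgn}$ once. So $\mathrm{sgn}$ is adjacent to some $\tau\ne\mathrm{sgn}$, and we take $\sigma=\chi'\otimes\tau$. The only remaining case is $E_6$ with $\ell=3$, where we take $\sigma=1\otimes\mathrm{sgn}$.

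In general, make this replacement on every factor for which $\ell$ is not very good. The product has central character $\chi'$, a power of $\chi$, so it descends to $M$. ∎

**Lemma 5.2.** *Let $H$ be $\mathbb Z$-graded, quasi-simple and simply connected, with $\ell$ not very good for $H$. If $\xi\in\mathfrak T(H)$ has central character $\chi$, then exactly one element of $\mathfrak T^\ell(H)$ has central character $\chi'$.*

*Proof. Existence.* Let $\xi=(M,\Delta(y,\rho))$. If $\xi\in\mathfrak T^\ell(H)$, then $\chi=\chi'$ by (5.2). Otherwise take $\sigma$ as in Lemma 5.1. The datum $[\Psi_M(y,\sigma)]$ has central character $\chi'$ and a smaller Levi subgroup. Conclude by induction on $\dim M$.

*Uniqueness.* Let $(M,C)$ represent an element of $\mathfrak T^\ell(H)$; then $M\ne H$. In types $B,C,D$ we have $\ell=2$, so all factors of $M$ have type $A_{n-1}$ with $n$ odd. Each such $n$ divides $|\pi_0Z(M)|$, and $\pi_0Z(M)$ is a quotient of the $2$-group $Z(H)$. So $M$ is a torus.

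In all types, therefore, a trivial central character forces $M$ to be a maximal torus of $H_0$, and these tori are conjugate.

For a nontrivial central character, the $H$-class of $M$ is determined and $y$ is regular in $\mathfrak m$. The torus $S=Z(M)^\circ$ is maximal in $R=Z_H(y,h,f)^\circ$. There are three cases, in each of which we decompose a representation $V$ of $H$ (see [La] for the Jordan blocks):

| $H$ | $M$ | $R$ | $V$ as an $SL_2\times R$-module |
|---|---|---|---|
| $SL_n$ | $(A_{d-1})^{n/d}$ | $SL_{n/d}$ | $\mathbf n=(d,n/d)$ |
| $E_6$ | $2A_2$ | $G_2$ | $\mathbf{27}=(3,7)+(5,1)+(1,1)$ |
| $E_7$ | $(3A_1)''$ | $F_4$ | $\mathbf{56}=(2,26)+(4,1)$ |

Irreducible modules are denoted by their dimensions. Let $U$ be the $R$-module in the first summand.

Let $(M',C')$ be a second datum in $\mathfrak T^\ell(H)$ with the same central character. Choose $g\in H$ carrying $M'$ and its triple to $M$ and its triple. Then
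$$\lambda=h/2+z,\qquad g\lambda=h/2+z'$$
for rational cocharacters $z,z'$ of $S$.

The cocharacters $\lambda$ and $g\lambda$ have the same formal character on $V$. Subtract the summands other than the first, and cancel the nonzero $SL_2$-character in the group ring $\mathbb Z[\mathbb Q]$, which is a domain. This shows that $z$ and $z'$ have the same eigenvalues on $U$.

These eigenvalues determine a dominant rational cocharacter. Indeed, in each case the top $\operatorname{rank}R$ weights of $U$ form a chain, lie above all other weights, and are linearly independent. For $F_4$ they are the short roots $1232,1231,1221,1121$.

Hence $z'=wz$ for some $w\in N_R(S)$. The element $w^{-1}g$ centralizes $\lambda$, so it lies in $H_0$. It carries $M'$ to $M=Z_H(S)$. It carries $C'$ to $C$, because these objects are determined by their central characters. ∎

### 5.2. Definition and fibres

For $H$ as in Lemma 5.2, let $r(\xi)$ be the element provided by that lemma. If $\ell$ is very good for $H$, let $r$ be the identity. For general $G$ with $m=0$, define $r$ factor by factor using (5.1). It replaces the central character $\chi$ by $\chi'$, so it is a well-defined retraction onto $\mathfrak T^\ell(G)$.

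For $L=L^\mu$ we have
$$r_G[\eta]=[r_L\eta]. \tag{5.3}$$
It suffices to check this for $G$ quasi-simple and simply connected. If $\ell$ is very good, both retractions are the identity. Otherwise both sides lie in $\mathfrak T^\ell(G)$ and have the same central character, so Lemma 5.2 applies.

For $m>0$, define $r_G(M,C)=[r_M(M,C)]$. This is again a retraction satisfying (5.3). The table in §1.3 follows from the proof of Lemma 5.2.

**Proposition 5.3.** *The fibres of $r\Psi$ are the classes of the equivalence relation on $\mathcal I_{\mathbb K}(G)$ generated by having the same value of $\Psi$ and by adjacency of representations of the same group $A_x$.*

*Proof.* We first show that adjacent representations have the same value of $r\Psi$. By (3.2), (5.3) and (5.1), we may assume that $m=0$ and that $G$ is quasi-simple and simply connected. If $\ell$ is very good, then $\ell\nmid|A_x|$ and adjacent representations are equal. Otherwise $r\Psi$ depends only on the central character modulo $\ell$, which adjacent representations share.

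Conversely, since $r$ is a retraction, it suffices to show that every equivalence class meets $\Psi^{-1}(\mathfrak T^\ell(G))$. Among the values of $\Psi$ on the class, choose $(M,\Delta(y,\rho))$ with $\dim M$ minimal. By (3.3), the class contains $(y,\rho)$.

If $\ell$ were not very good for $M$, the class would also contain the pair $(y,\sigma)$ of Lemma 5.1. By (3.2) and (3.3), $\Psi_G(y,\sigma)=[\Psi_M(y,\sigma)]$. This datum has a smaller group, a contradiction. ∎

## 6. Proof of Theorem A

For $(x,\sigma)\in\mathcal I_k(G)$, choose an irreducible $\rho$ whose reduction contains $\sigma$, and put
$$\beta(x,\sigma)=r\Psi(x,\rho).$$
By Proposition 5.3, $\beta$ is well defined and constant on Brauer blocks. It is onto $\mathfrak T^\ell(G)$, and $\beta_G(x,\sigma)=[\beta_{L_x}(x,\sigma)]$.

For $\Lambda\in\{\mathbb O,k\}$, let $D(G,\Lambda)_\xi$ consist of those $K$ for which each $H^i(K_x)$ belongs to the sum of the Brauer blocks labelled $\xi$. These triangulated subcategories generate $D(G,\Lambda)$, and property (2) holds by definition.

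We first prove two statements over $k$:

- **(O)** The categories $D(G,k)_\xi$ are mutually orthogonal.
- **(I)** $\operatorname{Ind}_\mu D(L^\mu,k)_\eta\subset D(G,k)_{[\eta]}$ for all $\mu$.

Suppose (O) and (I) are known for $L^\mu$, $L^\nu$ and their graded Levi subgroups. By adjunction, restriction inside these groups is also compatible with labels. Lemma 2.1 then gives:

**(6.1)** If $K\in D(L^\nu,k)_\eta$, then $\operatorname{Res}_\mu\operatorname{Ind}_\nu K$ has components only with labels $\eta'$ such that $[\eta']=[\eta]$. Hence $\operatorname{Hom}^\bullet(\operatorname{Ind}_\nu K,\operatorname{Ind}_\mu K')=0$ whenever $K'$ has a label $\eta'$ with $[\eta']\ne[\eta]$.

### Step 1: $m=0$ and $\ell$ rather good

Here $\beta=\Psi$ under the identification $\mathcal I_k=\mathcal I_{\mathbb K}$. We use induction on $\dim G$, so (6.1) is available when $L^\mu$ and $L^\nu$ are proper.

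*Proof of (I).* Let $L=L^\nu\ne G$ and $K\in D(L,k)_\eta$. Suppose $\rho$ occurs in $(\operatorname{Ind}_\nu K)_x$. If $M_x\ne G$, then Lemma 2.2(b), (6.1) and (3.2) give $\beta(x,\rho)=[\eta]$.

If $M_x=G$, then $G$ is distinguished and the orbit of $x$ is open. Lemma 2.3(b) gives $\operatorname{Hom}^\bullet(\Delta(x,\rho),\operatorname{Ind}_\nu K)\ne0$. So the $\eta$-component of $\operatorname{Res}_\nu\Delta(x,\rho)$ is nonzero.

Apply Lemma 4.2 to this component. By (O) and (I) for $L$, the resulting datum $(M,C)$ has class $\eta$. By (F1) and (F2),
$$\operatorname{Hom}^\bullet(\Delta(x,\rho),\operatorname{Ind}_\mu C_k)\neq0$$
for some $\mu$ with $L^\mu=M$. Thus $\rho$ occurs in $(\operatorname{Ind}_\mu C_k)_x$. By Theorem 4.3(a), its lift occurs in $(\operatorname{Ind}_\mu C)_x$. Now (3.1) gives $\beta(x,\rho)=[\eta]$.

*Proof of (O).* By (3.2), simple $A_x$-modules with different labels have no common $B_x$-constituent. Lemma 2.3(a) therefore gives orthogonality on each single orbit.

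Let $\Delta=\Delta(x,\rho)$ have label $\xi$. We claim that
$$\operatorname{Hom}^\bullet(\Delta,\operatorname{Ind}_\mu K')=0\quad\text{if }L^\mu\ne G,\ K'\in D(L^\mu,k)_\eta,\ [\eta]\ne\xi. \tag{6.2}$$
If the orbit of $x$ is open, this follows from (I) and orthogonality on that orbit. Otherwise $L_x\ne G$, and it follows from Lemma 2.2(c) and (6.1).

Now let $\Delta'=\Delta(x',\rho')$ have label $\xi'\ne\xi$. We show that $\operatorname{Hom}^\bullet(\Delta,\Delta')=0$.

- If the orbit of $x'$ is not open, use Lemma 2.2(c) and (6.2).
- If both orbits are open, they coincide, and we use orthogonality on that orbit.
- If only the orbit of $x'$ is open, write $\Delta=\operatorname{Ind}_\mu\Delta_{L_x}(x,\rho)$. By (6.2) applied to $\Delta'$, the object $\operatorname{Res}_{\bar\mu}\Delta'$ has components only over $\xi'$. The vanishing follows from (F3).

### Step 2: $m=0$ and $\ell$ arbitrary

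First let $G$ be quasi-simple and simply connected. If $\ell$ is very good, Step 1 applies. Otherwise, by Lemma 5.2, the label $\beta(x,\sigma)$ determines and is determined by the central character of $\sigma$.

The centre $Z(G)$ acts on the identity functor of $D(G,k)$ [AHJR, Appendix A]. So objects $\Delta(x,\sigma)$ with different central characters are orthogonal, which is (O). The centre acts trivially on $G_0\times^{P_0}\mathfrak p_1$, so induction preserves central characters, which gives (I).

For general $G$, use (5.1). After forgetting equivariance, the objects $\Delta(x,\sigma)$, and the inductions of such objects, are external products over the simple factors. Labels are also computed factor by factor. This gives (I). Statement (O) follows from the Künneth formula and (2.1).

### Step 3: $m>0$

All groups $L^\mu$ are $\mathbb Z$-graded, so (6.1) now holds for all $\mu,\nu$. By Lemma 2.2(c), each $\Delta(x,\sigma)$ is induced from an object whose label lies over $\beta(x,\sigma)$. Hence (6.1) gives (O).

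It also shows that, for $K$ of label $\eta$, $\operatorname{Hom}^\bullet(\operatorname{Ind}_\nu K,-)$ vanishes on every summand other than $[\eta]$. This gives (I).

### Step 4: integral coefficients

For $K,K'\in D(G,\mathbb O)$, the nonequivariant complex $R\operatorname{Hom}(K,K')$ has finitely generated cohomology and commutes with derived reduction to $k$. By Nakayama's lemma and (2.1),
$$\operatorname{Hom}^\bullet(K,K')=0\iff\operatorname{Hom}^\bullet(k\otimes^LK,k\otimes^LK')=0. \tag{6.3}$$
Also, $K\in D(G,\mathbb O)_\xi$ if and only if $k\otimes^LK\in D(G,k)_\xi$. So (O) and (I) hold over $\mathbb O$. This proves the decomposition and property (3).

### Step 5: indecomposability

Suppose $D(G,\Lambda)=D'\oplus D''$. For an indecomposable $\Lambda A_x$-module $V$, the object $\Delta(x,V)$ is indecomposable, so it lies in $D'$ or in $D''$. Indecomposable modules in the same Brauer block are connected by a chain of nonzero homomorphisms. Thus each Brauer block lies entirely on one side.

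This partitions $\mathcal I_{\mathbb K}(G)$ into two sets closed under adjacency. Let $V,V'$ be lattices in representations on opposite sides. Then $\operatorname{Hom}^\bullet(\Delta(x,V),\Delta(x',V'))=0$ over $\mathbb O$, using (6.3) if $\Lambda=k$. The same vanishing follows over $\mathbb K$.

The partition therefore defines a decomposition of $D(G,\mathbb K)$. By Proposition 3.1, both parts are unions of fibres of $\Psi$. By Proposition 5.3, they are unions of fibres of $r\Psi$. Hence each $D(G,\Lambda)_\xi$ lies entirely in $D'$ or in $D''$. This proves property (1) and completes the proof. ∎

## References

[AC] P. Achar, T. Chatterjee, *Equivariant sheaves for classical groups acting on Grassmannians*, arXiv:2411.03158.

[AHJR] P. Achar, A. Henderson, D. Juteau, S. Riche, *Constructible sheaves on nilpotent cones in rather good characteristic*, Selecta Math. 23 (2017); arXiv:1507.06581.

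[Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).

[Ca] R. Carter, *Finite Groups of Lie Type*, Wiley, 1985.

[C1] T. Chatterjee, *Study of parity sheaves arising from graded Lie algebra*, arXiv:2007.12638.

[C2] T. Chatterjee, *A note on primitive pairs for graded Lie algebras*, arXiv:2510.24506.

[En] M. Enguehard, *Sur les $l$-blocs unipotents des groupes réductifs finis quand $l$ est mauvais*, J. Algebra 230 (2000).

[Ka] N. Karpenko, *Cohomology of relative cellular spaces and of isotropic flag varieties*, St. Petersburg Math. J. 12 (2001).

[KL] D. Kazhdan, G. Lusztig, *Proof of the Deligne–Langlands conjecture for Hecke algebras*, Invent. Math. 87 (1987).

[La] R. Lawther, *Jordan block sizes of unipotent elements in exceptional algebraic groups*, Comm. Algebra 23 (1995).

[Li] W. Liu, *Generalised Springer correspondence for $\mathbb Z/m$-graded Lie algebras*, arXiv:1806.10791.

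[L1] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984).

[L2] G. Lusztig, *Study of perverse sheaves arising from graded Lie algebras*, Adv. Math. 112 (1995).

[LY], [LY2], [LY3] G. Lusztig, Z. Yun, *$\mathbb Z/m$-graded Lie algebras and perverse sheaves*, I, II, III, arXiv:1602.05244, 1604.00659, 1607.07916.

[RR] L. Rider, A. Russell, *Perverse sheaves on the nilpotent cone and Lusztig's generalized Springer correspondence*, arXiv:1409.7132.
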